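# Random walk and Brownian loop soups can be coupled at bounded distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We couple the random walk loop soup on $\mathbb Z^d$ with the Brownian loop soup so that, almost surely, every loop of diameter greater than a constant, anywhere in space, is matched with a loop of the other soup at bounded distance up to reparametrization. An infinite random walk and a Brownian motion can be coupled in the same way. For linearly parametrized discrete-time loops, we show that the optimal error is logarithmic in every dimension.

## 1. Introduction

### Previous results

Rescale the simple random walk loop soup on $\mathbb Z^d$ by $1/N$. The known quantitative couplings with the Brownian loop soup [LW] match the loops that are rooted in a ball of radius $r$ and have more than about $N^\theta$ steps. They fail on an event of small probability.

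| Source | Walk | Range of $\theta$ | Uniform distance |
|---|---|---|---|
| Lawler–Trujillo Ferreras [LTF] | discrete time, $d=2$ | $\theta>2/3$ | $N^{-1}\log N$ |
| Sapozhnikov–Shiraishi [SS] | discrete time, $d\ge3$ | $\theta>2d/(d+4)$ | $N^{-1/4}\log N$ |
| Qian [Q] | continuous time, or $d\le2$ | $\theta>0$ | $N^{-1}\log N$ |
| Qian [Q] | discrete time, $d\ge3$ | $\theta>0$ | $N^{(a-d)/(2d)}\log N$ |

In [Q] the failure probability at intensity $\lambda$ is $O(\lambda r^dN^{-a})$. Pang [P] proves convergence, without a rate, on a large class of planar graphs. To my knowledge, $N^{-1}\log N$ is the best known bound for $d\ge2$, even for the Hausdorff distance between traces. The logarithm comes from the Komlós–Major–Tusnády approximation [KMT].

### New results

Let $\mathcal X$ be the Polish space of continuous loops in $\mathbb R^d$ with the Fréchet distance
$$d_F(\gamma,\gamma')=\inf_\varphi\sup_t|\gamma(t)-\gamma'(\varphi(t))|.$$
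Here $\varphi$ ranges over orientation-preserving homeomorphisms of the circle, and loops at distance zero are identified. This distance dominates the Hausdorff distance. We define $d_F$ likewise for curves indexed by $[0,\infty)$.

Call a finitely supported probability $p$ on $\mathbb R^d$ **admissible** if its support generates a lattice $\Lambda$ of rank $d$ and its characteristic function satisfies
$$1-\hat p(u)=(\tau+i\,b\cdot u)|u|^2+O(|u|^4)\qquad\text{for some }\tau>0,\ b\in\mathbb R^d.\tag{1}$$
Condition (1) holds for every symmetric law with scalar covariance. Thus simple random walk on $\mathbb Z^d$ and on the triangular lattice are admissible.

The loop measure $\mu_p$ gives mass $k^{-1}p(y_1)\cdots p(y_k)$ to each loop with root in $\Lambda$ and steps $y_1,\dots,y_k$. We interpolate linearly and discard constant loops. The Brownian loop measure is
$$\mu^{\rm br}=\int_{\mathbb R^d}\int_0^\infty t^{-1}(2\pi t)^{-d/2}\,\mathbb P^{\rm br}(z,z;t)\,dt\,dz,$$
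where $\mathbb P^{\rm br}(z,z;t)$ is the law of the Brownian bridge. The soup of $\mu$ at intensity $\lambda$ is the Poisson process with intensity $\lambda\mu$.

**Theorem 1.** Let $d\ge1$ and let $p$ be admissible. There are $C=C(p)$ and a coupling of the soups of $\mu_p$ and $\mu^{\rm br}$, increasing in $\lambda$, with the following property. Almost surely, for every $\lambda$, there is a partial matching of the two soups such that:

1. every loop of diameter greater than $C$, in either soup and anywhere in $\mathbb R^d$, is matched;
2. matched loops satisfy $d_F\le C$.

After rescaling, the distance is $C/N$ and all loops of diameter greater than $C/N$ are matched. The logarithm, the cutoff $N^\theta$, the radius $r$ and the failure probability all disappear. The theorem also covers continuous-time walks, whose nonconstant loops give the same soup in $\mathcal X$.

The order $1/N$ is optimal. Indeed, the maximum of the first coordinate is an integer for loops on $\mathbb Z^d$, and is equidistributed modulo $1$ for Brownian loops.

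**Theorem 2.** A random walk $S$ with admissible step law and a standard Brownian motion $B$, both started at $0$, can be coupled so that almost surely there are times $0=t_0\le t_1\le\cdots\to\infty$ with
$$|B_t-S_k|\le C(p)\qquad\text{for all }k\ge0,\ t\in[t_k,t_{k+1}].$$

For simple random walk on $\mathbb Z$, this is Skorokhod's embedding.

Theorem 1 does not control roots or durations. Our last theorem, which uses a different coupling, treats the distance of [LTF, SS, Q] between rooted loops with durations $t_\gamma,t_{\tilde\gamma}$:
$$\Delta(\gamma,\tilde\gamma)=\sup_{0\le s\le1}|\gamma(st_\gamma)-\tilde\gamma(st_{\tilde\gamma})|.$$

**Theorem 3.** Consider discrete-time simple random walk on $\mathbb Z^d$, $d\ge1$.

(a) There is a coupling, increasing in $\lambda$, that matches all random walk loops $\tilde\gamma$ bijectively with the Brownian loops $\gamma$ of duration at least a constant $a_1$. The root of $\gamma$ lies in the unit cube centred at $\tilde\gamma(0)$, and $|t_\gamma-t_{\tilde\gamma}/d|\le C$. For all $R\ge1$ and $x\ge0$,
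$$\mathbb P\big(\Delta(\gamma,\tilde\gamma)>x\text{ for some pair with }|\tilde\gamma(0)|\le R\big)\le C\lambda R^de^{-cx}.$$
The constants depend only on $d$.

(b) Fix $\lambda>0$ and $\theta\in(0,2)$. There is $c>0$ such that, with probability tending to one as $N\to\infty$, some Brownian loop $\gamma$ with $|\gamma(0)|\le N$ and $t_\gamma\in[N^\theta,2N^\theta]$ has $\Delta(\gamma,\tilde\gamma)\ge c\log N$ for every nearest-neighbour loop $\tilde\gamma$ with at most $2dt_\gamma$ steps.

Taking $R=rN$ and $x=c^{-1}(a+d)\log N$ in (a) gives rescaled distance $O(N^{-1}\log N)$ with failure probability $O(\lambda r^dN^{-a})$ in every dimension. This is the improvement anticipated in [Q, Remark 1.5]. By (b), it is sharp.

### Method

We interpolate between two admissible laws. By (1), the derivative of the step law, spread over $n$ steps, has size about $n^{-2}$. Transporting it by local changes of the path costs a factor $\sqrt n$, and each step lies in $n$ windows of length $n$. Scale $n$ therefore contributes about $n^{-1/2}$, which is summable over dyadic $n$ (Sections 3 and 4). Section 5 converts this into Hall's matching condition. Section 6 compares the walk with its copy on $\frac12\Lambda$ and iterates.

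Besides standard limit theorems and Hoeffding's inequalities (with and without replacement), we use three results.

* **Strassen [St].** Finite measures $\mu,\nu$ of equal mass on Polish spaces have a coupling supported on a closed relation $\Gamma$ if $\mu(A)\le\nu(\Gamma(A))$ for all compact $A$.
* **The $L^1$ Poincaré inequality of Pisier and Talagrand [T].** For real $g$ on $\{0,1\}^m$ with the uniform measure,
$$E|g-Eg|\le C\,E\Big(\sum_i|g(\epsilon)-g(\epsilon^{(i)})|^2\Big)^{1/2}.\tag{2}$$
Here $\epsilon^{(i)}$ is $\epsilon$ with bit $i$ flipped, and $C$ is universal.
* **[LTF, Theorem 6.4].** A one-dimensional simple random walk bridge of even length $n\ge2$ and a Brownian bridge of duration $n$ can be coupled with $E\exp(c\sup|S-B|)\le Cn^C$.

## 2. Reductions

### Words

Fix a finite set of steps $\mathcal S$. A word $w$ in this alphabet has length $|w|$, sum $\Sigma w$ and weight $p(w)=\prod_ip(w_i)$. It is *closed* if $\Sigma w=0$.

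We multiply signed measures on words by concatenation, as noncommutative power series. The unit $1$ is the point mass at the empty word, and $[y]$ is the point mass at the letter $y$. Put
$$K=\sum_yp(y)[y],\qquad\sigma(F)=\sum_w\sigma(w)F(w).$$
Let $\pi\sigma$ be the image of $\sigma$ under $\Sigma$, so that $\pi(\sigma\sigma')=\pi\sigma*\pi\sigma'$.

A lattice loop is a pair $(z,w)$ with $z\in\Lambda$ and $w$ closed and nonempty. Let $f$ be a function of lattice loops that is invariant under rerooting. Put $F(w)=\sum_zf(z,w)$, and $F=0$ on all other words. Then $F$ is invariant under cyclic rotation. With a dot denoting the derivative in a parameter of $K$, this gives
$$\mu_p(f)=\sum_{k\ge1}\frac1kK^k(F),\qquad\dot\mu_p(f)=\sum_{k\ge0}(\dot KK^k)(F).\tag{3}$$

### An equivalence relation

Let $A^C$ be the closed $C$-neighbourhood of $A\subset\mathcal X$. Write $\mu\approx_C\nu$ if
$$\mu(A)\le\nu(A^C)\quad\text{and}\quad\nu(A)\le\mu(A^C)$$
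for every compact set $A$ of loops of diameter greater than $2C$. By inner regularity, the same then holds for Borel sets.

Write $p\sim_Cp'$ if $\mu_p\approx_C\mu_{p'}$ and the two infinite walks from $0$ can be coupled with $d_F\le C$ almost surely. These relations compose, and the constants add. Write $p\sim p'$ if $p\sim_Cp'$ for some $C$.

Call a finite set $Q\ni0$ *pointed* if some linear form is positive on $Q\setminus\{0\}$.

**Lemma 4.** Let $p$ be admissible, with support $\mathcal S$ and lattice $\Lambda$.

(i) $p\sim(p+\delta_0)/2$.

(ii) If $\Lambda'$ has index two in $\Lambda$ and $\mathcal S\cap\Lambda'=\emptyset$, then $p\sim p*p$, and $p*p$ has lattice $\Lambda'$.

(iii) If $Q\subset\mathcal S$ is pointed, then $p\sim p'$ for an admissible $p'$ with support $\mathcal S+Q$.

*Proof.* (i) Delete the zero steps. For loops, use $\sum_{n\ge k}\frac1n\binom nk2^{-n}=\frac1k$.

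(ii) Observe the walk every second step. Each loop has even length $2k$, and half of its rerootings start in $\Lambda'$. So we may use only those roots, with factor $1/k$ in place of $1/(2k)$.

(iii) Let $H=\frac12\sum_{y\in Q\setminus\{0\}}p(y)[y]$, and define $K_t$ by
$$1-K_t=(1+tH)(1-K).$$
Then $K_1=K-H+HK$ is the law of the following block: take one step, and if it lies in $Q\setminus\{0\}$, take another with probability $1/2$. The law $p'=\pi K_1$ has support $\mathcal S+Q$ and satisfies (1). Replacing blocks by their chords couples the walks.

For finitely supported $F$ as in (3),
$$\frac d{dt}\sum_k\frac1kK_t^k(F)=\big(\dot K_t(1-K_t)^{-1}\big)(F)=-\big(H(1+tH)^{-1}\big)(F)=0,$$
because no nonempty word in $Q\setminus\{0\}$ is closed. So $K_1$ and $K$ define the same measure on unrooted loops. Replacing blocks by chords turns this measure into $\mu_{p'}$ and moves each loop a bounded distance. ∎

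Fix a basis $e_1,\dots,e_d$ of $\Lambda$. Call $\mathcal S$ *good* if it contains $0$ and all $\pm e_i$, and is connected by steps $\pm e_i$.

**Lemma 5.** Two admissible laws with the same lattice are respectively equivalent to two admissible laws with a common good support.

*Proof.* By Lemma 4(i), assume that both supports $\mathcal S_0,\mathcal S_1$ contain $0$. Let $v_i$ be a vertex of the convex hull of $\mathcal S_i$. Consider the following finite list of pointed sets: the two sets $\mathcal S_i-v_i$, and the sets $\{0,y\}$ with $y$ or $-y$ in $\mathcal S_0\cup\mathcal S_1\cup\{e_1,\dots,e_d\}$.

The laws have mean zero, so each $\mathcal S_i$ generates $\Lambda$ as a semigroup. Hence, for large $k$, the Minkowski sum $Z_i=\sum_{y\in\mathcal S_i}\{0,y,\dots,ky\}$ contains every set on the list.

By Lemma 4(iii) we can pass from $\mathcal S_i$ to $\mathcal S_i+Z_i$, and then add any sets from the list. Since $\mathcal S_i+\{0,-v_i\}=(\mathcal S_i-v_i)+\{0,v_i\}$, both laws can reach the support
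$$\mathcal S_0+\mathcal S_1+\{0,-v_0\}+\{0,-v_1\}+Z_0+Z_1.$$
Finally add a large centred box, which is a sum of sets $\{0,e_i\}$ and $\{0,-e_i\}$. The result is a union of boxes containing $0$, so it is good. ∎

Sections 3–5 prove the following.

**Proposition 6.** Admissible laws $p_0,p_1$ with the same good support $\mathcal S$ satisfy $p_0\sim p_1$.

In those sections $p=p_s=(1-s)p_0+sp_1$, so that $p\ge\kappa>0$ on $\mathcal S$. All constants are uniform in $s\in[0,1]$.

## 3. An isoperimetric inequality for words

For each $v\in\mathcal S-\mathcal S$, fix a word $\omega_v$ with sum $v$. Let $L=2\max_v|\omega_v|+2$. A **move** replaces a subword of length at most $L$, at a specified position, by a word of length at most $L$ with the same sum. Either word may be empty. Put
$$|\nabla F|(w)=\sum_{\text{moves }w\to w'}|F(w)-F(w')|,\qquad\mathcal E_n(F)=\sum_{|w|\le5n}p(w)|\nabla F|(w).$$

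Let $\mathbf k(w)=(k_y)_{y\in\mathcal S}$ be the vector of letter counts. Write $|\mathbf k|=\sum k_y$ and $\Sigma\mathbf k=\sum k_yy$, and let $\delta_y$ denote the coordinate vectors of $\mathbb Z^{\mathcal S}$. Since $\mathcal S$ is good, each letter can be split successively into basis steps, which can then be sorted and cancelled. This proves two facts.

* **(F1)** Any two words with the same sum are connected by moves.
* **(F2)** The lattice $\{\mathbf k\in\mathbb Z^{\mathcal S}:\Sigma\mathbf k=0\}$ is generated by the vectors $\delta_y+\delta_z-\delta_{y+z}$ with $y,z,y+z\in\mathcal S$.

Let $\Omega_{\mathbf k}$ be the set of words with counts $\mathbf k$, and let $E_{\mathbf k}$ be the uniform average over it. Put $D(\mathbf k)=E_{\mathbf k}|\nabla F|$. Let $D^*(\mathbf k)$ be the sum of $D(\mathbf k')$ over all $\mathbf k'$ with $\Sigma\mathbf k'=\Sigma\mathbf k$ within a sufficiently large constant distance of $\mathbf k$.

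In the next two lemmas, $n$ is large and $\kappa n/2\le k_y\le5n$ for all $y$. In particular, $|\Omega_{\mathbf k'}|\asymp|\Omega_{\mathbf k}|$ whenever $\mathbf k'=\mathbf k+O(1)$.

**Lemma 7.** $E_{\mathbf k}|F-E_{\mathbf k}F|\le C\sqrt n\,\log n\;D^*(\mathbf k)$.

*Proof.* Let $k=|\mathbf k|$. For $1\le j\le k$, the involution $a\mapsto j-a\pmod k$ reverses each of the intervals $[1,j-1]$ and $[j,k]$. Its two-element orbits, which we call *pairs*, thus form two nested families.

Let $P_j$ be the Markov operator that exchanges the two letters of each pair independently with probability $1/2$. Then $P=k^{-1}\sum_jP_j$ is one round of the swap-or-not shuffle of Hoang, Morris and Rogaway [HMR].

*One round.* Let $w^{ab}$ be $w$ with the letters at positions $a$ and $b$ exchanged. Applying (2) to the coin flips gives
$$E_{\mathbf k}|F-P_jF|\le C\sqrt n\;E_{\mathbf k}\max_{\text{pairs }a<b}|F(w)-F(w^{ab})|.$$

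Let $w[v;a,b]$ be $w$ with $\omega_v$ inserted after position $a$ and $\omega_{-v}$ inserted before position $b$. For $v=w_b-w_a$, two moves turn this word into $w^{ab}$. For any $v$, at most two moves turn it into $w[v;a+1,b-1]$, which we interpret as $w$ when the pair is innermost. By telescoping, the maximum above is at most
$$\sum_{\text{pairs}}\big|F(w^{ab})-F(w[w_b-w_a;a,b])\big|+\sum_v\sum_{\text{pairs}}\big|F(w[v;a,b])-F(w[v;a+1,b-1])\big|.$$

Split each term into single moves, and split the first sum according to the values of $(w_a,w_b)$. Each move then acts, within $O(1)$ of position $a$ or $b$, on an injective image of $w$ in some $\Omega_{\mathbf k'}$ with $\mathbf k'=\mathbf k+O(1)$ and the same sum. Each position belongs to at most one pair. The expectation of the last display is therefore at most $CD^*(\mathbf k)$, and
$$E_{\mathbf k}|F-PF|\le C\sqrt n\,D^*(\mathbf k).\tag{4}$$

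*Mixing.* We repeat the argument of [HMR]. Label the nonzero letters. Condition on the values of $j$ and on the trajectories of the first $l$ labelled letters. Let $\varrho$ be the conditional law of the position of the next labelled letter among the $h=k-l\ge k_0$ free positions.

A round averages $\varrho$ over each pair consisting of two free positions, and merely relocates its other values. Two given positions form a pair with probability $1/k$. So a round multiplies $E\sum(\varrho-1/h)^2$ by $1-h/(2k)\le1-c$.

By Cauchy–Schwarz and summation over $l$, the total variation distance to uniformity after $t$ rounds is at most $k^{3/2}(1-c)^{t/2}$, from any starting word. This is at most $1/4$ for some $t\le C\log n$. Since $P$ is symmetric, in $L^1(E_{\mathbf k})$ we obtain
$$\|F-E_{\mathbf k}F\|_1\le\|F-P^tF\|_1+\tfrac12\|F-E_{\mathbf k}F\|_1.$$
Now use $\|F-P^tF\|_1\le t\|F-PF\|_1$ and (4). ∎

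**Lemma 8.** Suppose that $0\le F\le1$ and $\mathbf k'=\mathbf k-\delta_y-\delta_z+\delta_{y+z}$, where $y,z,y+z\in\mathcal S$. Then
$$|E_{\mathbf k}F-E_{\mathbf k'}F|\le Cn^{-1/2}\log n\;D(\mathbf k)+Cn^{-2}.$$

*Proof.* Let $w$ be uniform in $\Omega_{\mathbf k-\delta_z}$. It has length $k-1$ and a fixed number $h\ge cn$ of letters $y$. For $0\le i\le k-1$, let $F_i$ be the value of $F$ after inserting $z$ behind the first $i$ letters of $w$. Then $E_{\mathbf k}F=E\,k^{-1}\sum_iF_i$. Put
$$u=E\,h^{-1}\sum_{i:\,w_i=y}F_i.$$

Replacing a uniformly chosen $y$ in $w$ by $y+z$ gives a uniform word of $\Omega_{\mathbf k'}$. Replacing the subword $yz$ by the letter $y+z$ is a move. Hence $|u-E_{\mathbf k'}F|\le CD(\mathbf k)/n$.

Summation by parts gives
$$E_{\mathbf k}F-u=E\sum_{i=0}^{k-2}\eta_i(F_i-F_{i+1}),\qquad\eta_i=\frac{i+1}k-\frac{\#\{l\le i:w_l=y\}}h.$$
By Hoeffding's inequality, $|\eta_i|\le n^{-1/2}\log n$ outside an event of probability $Ce^{-c\log^2n}$. The words defining $F_i$ and $F_{i+1}$ differ by one adjacent transposition, so $E\sum_i|F_i-F_{i+1}|\le CD(\mathbf k)$. The lemma follows. ∎

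Put $\xi(\mathbf k)=\mathbf k-|\mathbf k|p\in\mathbb R^{\mathcal S}$ and $\xi(w)=\xi(\mathbf k(w))$. This vector is additive under concatenation. Since $p$ has mean zero, $|\Sigma w|\le C\|\xi(w)\|$. Define the *tube*
$$\mathcal T(n,W)=\{\mathbf k:\ n\le|\mathbf k|\le4n,\ \|\xi(\mathbf k)\|\le W\sqrt n\}.$$
For fixed $W$ and large $n$, Stirling's formula gives
$$p(\Omega_{\mathbf k})\asymp n^{-(|\mathcal S|-1)/2}\tag{5}$$
for all $\mathbf k$ within bounded distance of the tube.

**Lemma 9.** Fix $W$ and let $n$ be large. Suppose that $\sigma$ is supported on words with counts in $\mathcal T(n,W)$, that $|\sigma(w)|\le\varepsilon p(w)$ for all $w$, and that $\pi\sigma=0$. Then, for every $F$,
$$|\sigma(F)|\le C\varepsilon\sqrt n\,\log n\;\mathcal E_n(F).$$

*Proof.* Decomposing $F$ into level sets, we may assume that $F$ takes values in $\{0,1\}$. Let $F^{\rm maj}(\mathbf k)$ be its majority value on $\Omega_{\mathbf k}$. A median minimizes the $L^1$ distance, so Lemma 7 also bounds $E_{\mathbf k}|F-F^{\rm maj}(\mathbf k)|$.

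Fix $x$, and let $\mathcal T_x$ be the set of vectors in the tube with sum $x$. For $\mathbf k,\mathbf k'\in\mathcal T_x$, choose integer vectors $\mathbf k=\mathbf k^0,\dots,\mathbf k^n=\mathbf k'$ with sum $x$ such that
$$\mathbf k^t=\mathbf k+\tfrac tn(\mathbf k'-\mathbf k)+O(1).$$
By convexity they lie within $O(1)$ of the tube. By (F2), consecutive ones differ by boundedly many of the changes in Lemma 8. Thus Lemmas 7 and 8 give
$$|F^{\rm maj}(\mathbf k)-F^{\rm maj}(\mathbf k')|\le C\sqrt n\log n\Big(D^*(\mathbf k)+D^*(\mathbf k')+\frac1n\sum_tD^*(\mathbf k^t)\Big)+\frac Cn.$$
The left side is $0$ or $1$. For large $n$ we may therefore drop the term $C/n$, after doubling the other constant.

If $t\le n/2$, then $(\mathbf k',\mathbf k^t)$ determines $\mathbf k$ up to $O(1)$ choices. If $t\ge n/2$, then $(\mathbf k,\mathbf k^t)$ likewise determines $\mathbf k'$. Sum over $\mathbf k$ and average over $\mathbf k'$. We find a value $c_x=F^{\rm maj}(\mathbf k')$ such that
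$$\sum_{\mathbf k\in\mathcal T_x}E_{\mathbf k}|F-c_x|\le C\sqrt n\log n\sum_{\mathbf k''}D(\mathbf k''),$$
where $\mathbf k''$ ranges over vectors with sum $x$ within $O(1)$ of the tube.

Since $\pi\sigma=0$, we have $\sigma(F)=\sum_w\sigma(w)(F(w)-c_{\Sigma w})$. Use (5) and sum over $x$. ∎

## 4. Bounding the derivative

We write $\lesssim$ for an inequality up to a factor $C(\log n)^C$, where $n$ is the current scale. Let $n_j=2^jn_0$, where $n_0$ is a large constant.

### Cutoffs

Fix a smooth $\chi:\mathbb R^{\mathcal S}\to[0,1]$ that equals $1$ on the ball of radius $1/4$ and vanishes outside the ball of radius $1/2$. For $n=n_j$, put $m=\lfloor n/\log^2n\rfloor$. Let $\vartheta$ equal $1$ on $[0,m]$ and $0$ on $[2m,\infty)$, and be linear in between. Define
$$\phi(\mathbf k)=\vartheta(|\mathbf k|)\,\chi\big(\xi(\mathbf k)/\sqrt n\big),\qquad M_j(w)=\phi(\mathbf k(w))p(w),\qquad T_j=1-M_j(1-K).$$

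For a word with counts $\mathbf k$ and last letter $y$,
$$T_j(w)=p(w)\big(\phi(\mathbf k-\delta_y)-\phi(\mathbf k)\big).$$
Hence $T_j$ is supported on words with $1\le|w|\le2m$ and $\|\xi(w)\|\le\sqrt n$, and
$$|T_j(w)|\le Cn^{-1/2}p(w).\tag{6}$$

Let $\bar T_j$ be the image of $T_j$ when the last letter is moved to a uniformly random position. Then $\pi\bar T_j=\pi T_j$, and
$$\bar T_j(w)=p(w)\sum_y\frac{k_y}{|w|}\big(\phi(\mathbf k-\delta_y)-\phi(\mathbf k)\big).$$
We have $\xi(\mathbf k-\delta_y)-\xi(\mathbf k)=p-\delta_y$. The average of these vectors with weights $k_y/|w|$ is $-\xi(\mathbf k)/|w|$. Taylor's formula therefore gives
$$|\bar T_j(w)|\le C\Big(\frac1m+\frac1{|w|}+\frac1n\Big)p(w)\le\frac C{|w|}p(w)\tag{7}$$
on the support of $\bar T_j$.

Without the factor $\chi$, the measure $T_j$ would be $m^{-1}\sum_{m<k\le2m}K^k$. By Hoeffding's inequality,
$$\Big\|T_j-\frac1m\sum_{m<k\le2m}K^k\Big\|_1\le Cne^{-c\log^2n}.\tag{8}$$

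### Smoothing

Both $1-\hat p_s$ and its derivative in $s$ have the form in (1), with $\tau$ of either sign for the derivative. So we can choose a linear combination $M_*$ of $[0],[e_1],\dots,[e_d]$, with bounded real coefficients, such that
$$\sigma_*=\dot K-M_*(1-K),\qquad g_0=\pi\sigma_*$$
satisfy $\hat g_0(u)=O(|u|^4)$.

As $\mathcal S$ is good, $|\hat p(u)|\le e^{-c|u|^2}$ on a centred fundamental domain of the dual torus. Fourier inversion gives
$$p^{*k}(0)\le Ck^{-d/2},\qquad\|g_0*p^{*k}\|_\infty\le Ck^{-2-d/2}.$$

Put $g_{j+1}=g_j*\pi T_j$. By (8), $\prod_j\|T_j\|_1$ is bounded. Applying (8) to the last convolution factor, we get
$$\|g_j\|_\infty\lesssim n_j^{-2-d/2},\qquad\operatorname{supp}g_j\subset\{|x|\le C_1\sqrt{n_j}\},\tag{9}$$
where $C_1$ depends only on $\mathcal S$.

### Lifting back to words

Define
$$\mathcal U_n=\{w:n\le|w|\le2n,\ \|\xi(w)\|\le W_0\sqrt n\},\qquad Z_n(x)=\sum_{w\in\mathcal U_n,\ \Sigma w=x}p(w).$$
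We choose $W_0$ large in terms of $C_1$, and then $n_0$ large. We claim that
$$Z_n(x)\ge cn^{1-d/2}\qquad\text{for }x\in\Lambda,\ |x|\le C_1\sqrt n,\ n\ge n_0.\tag{10}$$

Indeed, for each $k\in[n,2n]$, the integer vectors with $|\mathbf k|=k$ and $\Sigma\mathbf k=x$ form a coset of a fixed lattice of rank $|\mathcal S|-1-d$. Its affine span passes within $C|x|$ of $kp$. So at least $cn^{(|\mathcal S|-1-d)/2}$ of these vectors satisfy $\|\xi\|\le W_0\sqrt n$. Now (5) gives (10).

For $w\in\mathcal U_{n_j}$, set
$$\sigma_j(w)=\frac{g_j(\Sigma w)}{Z_{n_j}(\Sigma w)}\,p(w),$$
and set $\sigma_j=0$ elsewhere. Then $\pi\sigma_j=g_j$, so $\sigma_j$ has total mass zero. By (9) and (10),
$$|\sigma_j(w)|\lesssim n_j^{-3}p(w),\qquad\|\sigma_j\|_1\lesssim n_j^{-2}.\tag{11}$$

Put $\rho_*=\sigma_*-\sigma_0$ and $\rho_j=\sigma_jT_j-\sigma_{j+1}$. Since $\sigma_j=\rho_j+\sigma_{j+1}+\sigma_jM_j(1-K)$, for every $J$ we have
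$$\dot K=\rho_*+\sum_{j<J}\rho_j+\sigma_J+\Big(M_*+\sum_{j<J}\sigma_jM_j\Big)(1-K).\tag{12}$$

**Lemma 10.** There is a constant $n_*$ such that, for every $F$,
$$|\rho_*(F)|\le C\mathcal E_{n_*}(F),\qquad|\rho_j(F)|\lesssim n_j^{-5/2}\mathcal E_{n_j}(F).$$

*Proof.* The measure $\rho_*$ has bounded coefficients on a fixed finite set of words, and $\pi\rho_*=0$. The first bound follows from (F1).

Let $n=n_j$ and $W=2W_0+1$. The measure $\sigma_j\bar T_j-\sigma_{j+1}$ is supported over $\mathcal T(n,W)$ and is annihilated by $\pi$. By (7) and (11), its density with respect to $p(w)$ is $\lesssim n^{-3}\sum_{k\le2m}1/k\lesssim n^{-3}$. Lemma 9 gives the required bound for this measure.

It remains to bound $\sigma_j(T_j-\bar T_j)(F)$. The last letter is carried to its new position by adjacent transpositions at distinct positions, and these preserve $p(w)$. By (6) and (11), each of the at most $n$ possible lengths of the second factor contributes $\lesssim n^{-3}n^{-1/2}\mathcal E_n(F)$. ∎

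### The derivative bound

We treat two settings in parallel.

**Paths.** Here $\mathbf m_s$ is the law of the infinite walk from $0$. A *test function* $f$ is bounded and is determined by the path up to its exit from some bounded set. Put $\mathcal D(f)=\mathbf m_s(|\nabla f|)$.

**Loops.** Here $\mathbf m_s=\mu_{p_s}$, regarded as a measure on lattice loops. A *test function* $f$ is bounded, invariant under rerooting, and supported on nonconstant loops in some bounded set. It must also vanish on loops of length at most $\ell_0=2n_0+2L+2$. Put
$$\mathcal D(f)=\sum_{(z,w)}p(w)\sum_{w\to w'}|f(z,w)-f(z,w')|,$$
where the inner sum is over moves that replace a prefix of $w$.

Exit times from a bounded set have exponential tails, uniformly in $s$. This justifies termwise differentiation in both settings.

**Proposition 11.** In both settings, $\big|\frac d{ds}\mathbf m_s(f)\big|\le C\,\mathcal D(f)$ for all test functions $f$, with $C$ independent of $f$.

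*Proof for paths.* For a finitely supported $\sigma$ of mass zero, put $\Phi(\sigma)=\sum_{k\ge0}(K^k\sigma\mathbf m_s)(f)$. The derivative is $\Phi(\dot K)$.

Prefixes that have already left the bounded set contribute zero. So $|\Phi(\sigma)|\le C_f\|\sigma\|_1$, and $\Phi(\sigma_J)\to0$. Since $K\mathbf m_s=\mathbf m_s$, the last term of (12) contributes nothing.

Apply Lemma 10 with the prefix and the suffix fixed. A given move lies in at most $Cn_j^2$ subwords of length at most $5n_j$. Hence
$$|\Phi(\rho_*)|\le C\mathcal D(f),\qquad|\Phi(\rho_j)|\lesssim n_j^{-1/2}\mathcal D(f).\tag{13}$$
Sum over $j$.

*Proof for loops.* With $F$ as in (3), put $\Phi(\sigma)=\sum_{k\ge0}(\sigma K^k)(F)$. Again the derivative is $\Phi(\dot K)$, and $|\Phi(\sigma_J)|\le C_f\|\sigma_J\|_1\to0$.

By rotation invariance, the moves at any one fixed position, summed over all words with weights $p(w)$, contribute at most $\mathcal D(f)$. Apply Lemma 10 with the suffix fixed. There are at most $Cn_j^2$ choices for the length of the first factor and the position of the move, so (13) holds again. Similarly, $\mathcal E_n(F)\le Cn\mathcal D(f)$.

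This time telescoping gives $\Phi(\sigma(1-K))=\sigma(F)$. Since $M_*(F)=0$, it remains to bound $\sum_j\nu_j(F)$, where $\nu_j$ is the restriction of $\sigma_jM_j$ to closed words. By (11), $|\nu_j(w)|\lesssim n_j^{-2}p(w)$. So the total mass $b_j$ of $\nu_j$, and also $B_j=\sum_{i\ge j}b_i$, are $\lesssim n_j^{-1-d/2}$ in absolute value.

Let $\beta_j$ be the probability measure $p(w)/Z_{n_j}(0)$ on the closed words of $\mathcal U_{n_j}$. Put
$$\nu_j'=\nu_j-B_j\beta_j+B_{j+1}\beta_{j+1}.$$
This measure has mass zero and is supported on closed words over $\mathcal T(n_j,W)$. By (10), its density is $\lesssim n_j^{-2}$. Lemma 9 gives
$$|\nu_j'(F)|\lesssim n_j^{-3/2}\mathcal E_{n_j}(F)\lesssim n_j^{-1/2}\mathcal D(f).$$
Finally, $\sum_j\nu_j(F)=\sum_j\nu_j'(F)$, because $\beta_0(F)=0$ and $B_J\beta_J(F)\to0$. ∎

## 5. From the derivative bound to Hall's condition

We let a neighbourhood of a set grow as $s$ increases. This is in the spirit of Kuwada's duality [Ku], and the growth is measured by a formula of Margulis–Russo type.

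A lattice path or loop with vertices $x_i$ **tracks** a curve $\alpha$ with radii $(r_i)$ if $\alpha$ can be cut into consecutive compact arcs $\alpha_0,\alpha_1,\dots$, possibly single points, with $\alpha_i\subset\bar B(x_i,r_i)$. For loops, the arcs go once around $\alpha$. When an infinite path tracks a curve of finite duration, only an initial segment of the path is used.

For two loops, or for two infinite curves, tracking with a constant radius is equivalent to a bound on $d_F$, up to an additive constant.

We need a compactness fact for lattice paths $\gamma_n$ from $0$ with uniformly bounded steps.

**(C)** Suppose that $(\gamma_n,\alpha_n)\to(\gamma,\alpha)$ locally uniformly, that $\gamma$ and $\alpha$ are unbounded, and that $\gamma_n$ tracks $\alpha_n|_{[0,n]}$ with radius $C$. Then $\gamma$ tracks $\alpha$ with radius $C$.

Indeed, the $k$-th cutting time stays bounded as $n\to\infty$, because $\alpha$ is unbounded. Take a diagonal subsequence. The limiting cutting times tend to infinity because $\gamma$ is unbounded.

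*Proof of Proposition 6.* Let $R=2L\max_{y\in\mathcal S}|y|$. Let $A$ be a finite set of lattice loops, or a finite set of finite lattice paths from $0$. Let $U_i$ be independent and uniform on $[0,3R]$. Define
$$f_r(\gamma)=\mathbb P_U\big(\gamma\text{ tracks some }\alpha\in A\text{ with radii }r+U_i\big).$$

The event is increasing in each $U_i$. Let $I_i(\gamma)$ be the probability that it holds with $U_i$ set to $3R$ but fails with $U_i$ set to $0$. The number $f_r(\gamma)$ is the normalized volume of a fixed set inside a moving cube $[r,r+3R]^k$. So it is Lipschitz in $r$, and for almost every $r$,
$$\partial_rf_r(\gamma)=\frac1{3R}\sum_iI_i(\gamma).\tag{14}$$

Suppose that $\gamma$ and $\gamma'$ differ by a move. Let $V$ and $V'$ index the vertices of the old and new subwords, endpoints included. We claim that
$$|f_r(\gamma)-f_r(\gamma')|\le C\Big(\sum_{i\in V}I_i(\gamma)+\sum_{i\in V'}I_i(\gamma')\Big).\tag{15}$$

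Use the same variables $U_i$ at the remaining, common vertices, and condition on them. Let $q,q'$ be the two conditional probabilities of tracking, say with $q\le q'$. Put $\epsilon=3^{-L-1}$.

If $q'>1-\epsilon$, then $\gamma'$ tracks some $\alpha\in A$ with all radii in $V'$ at most $r+R$. The union of the corresponding arcs lies within $r+2R$ of every vertex in $V$. Assign this union to the first vertex of $V$, and its endpoint to the others. This shows that $\gamma$ tracks $\alpha$ whenever $U_i\ge2R$ for all $i\in V$. Hence $q\ge\epsilon$.

So either $q'\le1-\epsilon$ or $q\ge\epsilon$. In both cases,
$$q'-q\le\epsilon^{-1}\big(q(1-q)+q'(1-q')\big).$$
By the Efron–Stein inequality, $q(1-q)$ is at most the sum of the conditional pivotal probabilities over $V$, and similarly for $q'$. Averaging proves (15).

Moves are reversible and change weights by bounded factors. So summing (15) and using (14) gives
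$$\mathcal D(f_r)\le C\,\mathbf m_s(\partial_rf_r).$$
For loops we have used the identity $\mathbf m_s(\sum_iI_i)=\sum_{(z,w)}p(w)I_0(z,w)$.

By Proposition 11, there is a constant $C_2$, independent of $A$, such that the absolutely continuous function
$$s\mapsto\mathbf m_s(f_{R+C_2s})$$
is nondecreasing on $[0,1]$, provided the $f_r$ involved are test functions. For paths they always are. For loops they are as soon as all loops in $A$ have diameter greater than $\ell_0R+2(4R+C_2)$.

Each element of $A$ tracks itself with radius $R$. Comparing $s=0$ with $s=1$, we get
$$\mathbf m_0(A)\le\mathbf m_1\big(\gamma\text{ tracks some }\alpha\in A\text{ with radius }4R+C_2\big).\tag{16}$$
For paths, the left side is the probability that the walk has an initial segment in $A$.

For loops, (16) extends to countable $A$ by monotone convergence. Exchanging $p_0$ and $p_1$, we obtain $\mu_{p_0}\approx_C\mu_{p_1}$.

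For paths, apply Strassen's theorem to the first $n$ steps of the $p_0$-walk and to the $p_1$-walk stopped on leaving a large ball. Both take countably many values. By (16), they can be coupled so that the second tracks the first with radius $4R+C_2$. Extend both to infinite walks and take a subsequential limit in law as $n\to\infty$. Skorokhod representation and (C) give a coupling with bounded $d_F$. ∎

## 6. Proofs of Theorems 1 and 2

By Lemma 5 and Proposition 6, all admissible laws with the same lattice are equivalent.

Let $\Lambda'$ have index two in $\Lambda$. The directions of the vectors in $\Lambda\setminus\Lambda'$ are dense in the sphere. So the convex cone spanned by the matrices $yy^T$, $y\in\Lambda\setminus\Lambda'$, contains every positive definite matrix.

Apply this to $\mathrm{Id}-\epsilon\sum_{y\in G}yy^T$, where $G\subset\Lambda\setminus\Lambda'$ is a finite generating set of $\Lambda$ and $\epsilon$ is small. After symmetrizing and normalizing, we obtain an admissible law with lattice $\Lambda$ and support in $\Lambda\setminus\Lambda'$. By Lemma 4(ii), admissible laws on $\Lambda$ are equivalent to those on $\Lambda'$. After $d$ such steps, they are equivalent to those on $2\Lambda$.

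By Lemma 4(i), we may assume that $p(0)>0$. Let $p^{(j)}$ be the image of $p$ under $x\mapsto2^{-j}x$. We have shown that $p\sim_Cp^{(1)}$ for some $C$. By scaling, $p^{(j)}\sim_{2^{-j}C}p^{(j+1)}$. Therefore
$$p\sim_{2C}p^{(j)}\qquad\text{for all }j.\tag{17}$$

*Proof of Theorem 2.* By (17), $S$ can be coupled to track the $p^{(j)}$-walk with a radius independent of $j$. After a linear time change, the latter walk converges in law to $B$ by Donsker's theorem. Take a subsequential limit of the couplings and apply (C). ∎

*Proof of Theorem 1.* Call a set of loops *confined* if its loops lie in a common ball and have diameters bounded away from zero. All our loop measures are finite on confined sets.

*Step 1: passing to the limit.* We have $\mu_{p^{(j)}}(\psi)\to\mu^{\rm br}(\psi)$ for bounded continuous $\psi$ with confined support. For rescaled durations in a compact subset of $(0,\infty)$, this follows from the local limit theorem and the invariance principle for bridges. The remaining durations are uniformly negligible, because
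$$\mathbb P\big(S_k=0,\ \operatorname{diam}S[0,k]\ge r\big)\le Ck^{-d/2}e^{-cr^2/k}.$$
This bound follows by applying Hoeffding's maximal inequality to one half of the loop and the local limit bound to the other half.

Apply the convergence to continuous functions lying between the indicators of a set and of its $1$-neighbourhood. Then (17) yields $\mu_p\approx_{C'}\mu^{\rm br}$ with $C'=2C+1$.

*Step 2: coupling the intensities.* Write $\mu=\mu_p$ and $\nu=\mu^{\rm br}$. Let $O$ be the set of loops of diameter greater than $3C'$ in the open ball of radius $r$. Let $Y$ be the set of loops of diameter at least $C'$ in the closed ball of radius $r+C'$. Add an isolated point $\dagger$, and put
$$\mu'=\mu|_Y+\nu(Y)\delta_\dagger,\qquad\nu'=\nu|_Y+\mu(Y)\delta_\dagger.$$

Let $\Gamma$ relate loops at distance at most $C'$, and relate $\dagger$, in both directions, to every point outside $O$. This relation is closed. We check Strassen's condition for a compact set $A$.

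* If $A\subset O$, it follows from $\mu\approx_{C'}\nu$.
* If $\dagger\notin A$ and $A\not\subset O$, then $\dagger\in\Gamma(A)$, and $\nu'(\{\dagger\})=\mu(Y)\ge\mu'(A)$.
* If $\dagger\in A$, every compact set $B$ disjoint from $\Gamma(A)$ lies in $O$, and $B^{C'}$ is disjoint from $A$. Since $\nu(B)\le\mu(B^{C'})$, taking complements gives the condition.

So $\mu'$ and $\nu'$ have a coupling supported on $\Gamma$. Discard the pairs involving $\dagger$ and let $r\to\infty$. The marginals are dominated by $\mu$ and $\nu$, which gives tightness on confined sets. A diagonal subsequence therefore converges to a measure $\Pi$ on pairs with $d_F\le C'$. The marginals of $\Pi$ are at most $\mu$ and $\nu$, with equality on loops of diameter greater than $3C'$.

*Step 3: the soups.* Take a Poisson process of pairs with intensity $\Pi\otimes d\lambda$. Add independent Poisson processes of unmatched loops, corresponding to the leftover parts of $\mu$ and $\nu$. The points with mark at most $\lambda$ give the two soups and the required matching. ∎

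## 7. Proof of Theorem 3

Call a nonnegative random variable $X$ *logarithmic* if $Ee^{cX}\le Cn^C$, with constants depending only on $d$. This property is preserved by sums of boundedly many terms, by maxima of polynomially many terms, and by conditioning on an event of probability at least $cn^{-C}$.

**Lemma 12.** For even $n\ge2$, the simple random walk bridge $S$ of length $n$ on $\mathbb Z^d$ and a standard Brownian bridge $B$ of duration $n$ can be coupled so that $\sup_t|S_t-B_t/\sqrt d|$ is logarithmic.

*Proof.* Condition on the sequence of axes used by $S$. The coordinates are then independent one-dimensional bridges, run with known clocks. We couple each of them, conditionally independently, with a standard Brownian bridge of duration $n$.

Fix a coordinate, and let $t_k$ be $d$ times the number of its steps up to time $k$. By [LTF, Theorem 6.4], this coordinate is within logarithmic distance of $V_k/\sqrt d$. Here $V_k$ is a Brownian bridge of duration $t_n$ evaluated at time $t_k$. It remains to couple $V$ with a one-dimensional Brownian bridge $B$ of duration $n$.

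Bisect $[0,n]$ repeatedly, as evenly as possible, into integer intervals. Suppose that $I=[a,b]$ is split at $k$ into $I'$ and $I''$. Let their lengths be $l',l''$ and their clock increments be $\tau',\tau''$. Put $l=l'+l''$ and $\tau=\tau'+\tau''$. With independent standard Gaussians $Z_I$, and the convention $0/0=0$, define
$$V_k=V_a+\frac{\tau'}\tau(V_b-V_a)+\sqrt{\frac{\tau'\tau''}\tau}\,Z_I,\qquad B_k=B_a+\frac{l'}l(B_b-B_a)+\sqrt{\frac{l'l''}l}\,Z_I.$$
Both processes have the correct conditional laws.

Let $\eta=|\tau'-l'|+|\tau''-l''|$. The two linear coefficients differ by at most $\eta/l$. The two square roots differ by at most $3\eta/\sqrt l$, since $xy/(x+y)$ has partial derivatives in $[0,1]$ and $l'l''/l\ge2l/9$. Put
$$q([a,b])=\frac{(t_b-t_a-(b-a))^2+(B_b-B_a)^2}{b-a}.$$
Then $\eta^2/l$, $(B_b-B_a)^2/l$ and $Z_I^2$ are all at most $C(q(I')+q(I''))$. So the error $e=V-B$ satisfies
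$$|e_k|\le\max(|e_a|,|e_b|)+C\big(q(I')+q(I'')\big).\tag{18}$$

Consider a branch $[0,n]=I_0\supset\dots\supset I_h$ ending in a unit interval, so that $h\le C\log n$. Let $J_i$ be the sibling of $I_i$ for $1\le i\le h$, and let $J_{h+1}=I_h$. The intervals $J_i$ with $i>j$ partition $I_j$, so
$$\sqrt{q(I_j)}\le\sum_{i>j}(2/3)^{(i-j-1)/2}\sqrt{q(J_i)}.$$
By Young's convolution inequality, $\sum_jq(I_j)\le C\sum_iq(J_i)$. By (18), $\max_k|e_k|$ is at most $C$ times the maximum of $\sum_iq(J_i)$ over the $n$ branches.

The Brownian part of this sum is chi-squared with $h$ degrees of freedom, hence logarithmic. For the unconditioned walk, the clock part is a sum of $h+1$ independent variables, which have uniformly bounded exponential moments by Hoeffding's inequality. It is therefore logarithmic. It remains so after conditioning on $S_n=0$, an event of probability at least $cn^{-d/2}$.

Finally, the largest oscillation of $B$ between consecutive integers is logarithmic. ∎

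*Proof of Theorem 3(a).* We use Qian's pairing of durations [Q, Section 4]. Let $q_n=\mathbb P(S_{2n}=0)/(2n)$, and define $a_n$ by
$$\int_{a_n}^\infty(2\pi)^{-d/2}t^{-1-d/2}\,dt=\sum_{k\ge n}q_k.$$
Since $q_n=n^{-1}(d/(4\pi n))^{d/2}(1+O(1/n))$, we have $a_n=2n/d+O(1)$.

The random walk loops of length $2n$ rooted at $z$ have total mass $q_n$. So do the Brownian loops with duration in $[a_n,a_{n+1})$ rooted in the unit cube centred at $z$. Use the same Poisson process in $\lambda$ to count both families. Couple the normalized shapes of corresponding loops by Lemma 12, and sample the Brownian root and duration independently.

Since $|\sqrt{t_\gamma}-\sqrt{2n/d}|\le C$, each such pair satisfies
$$\mathbb P(\Delta>x)\le\min(1,Cn^Ce^{-cx})\le C'n^{1/4}e^{-c'x}.$$
As $\sum_nq_nn^{1/4}<\infty$, the expected number of pairs with $|z|\le R$ and $\Delta>x$ is at most $C\lambda R^de^{-c'x}$. ∎

*Proof of Theorem 3(b).* We use the classical large deviation obstruction, which goes back to Bártfai [B]. Let $u=\epsilon\log N$. Among the Brownian loops with the stated root and duration, count those with $|\gamma(u)-\gamma(0)|\ge(2d+2)u$. Their number is Poisson with mean at least
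$$c\lambda N^{d-\theta d/2}e^{-Cu},$$
which tends to infinity for small $\epsilon$.

A nearest-neighbour loop with at most $2dt_\gamma$ steps moves at most $2du$ during the fraction $u/t_\gamma$ of its duration. It is therefore at distance at least $u$ from such a $\gamma$, either at $s=0$ or at $s=u/t_\gamma$. ∎
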